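\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{latexsym,amssymb,amsmath}

\newenvironment{proof}{\noindent{\bf Proof:\ }}{\hfill$\Box$\par\bigskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\prob}[1]{\textnormal{\textsc{#1}}}
\newcommand{\cc}[1]{\textnormal{\textbf{#1}}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}

\title{Constraints closed under Mal'cev substitutions\\ have exact gaps at location 1}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{maximum constraint satisfaction problem} (\prob{Max CSP}) one
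looks for an assignment that satisfies as many of the given constraints as
possible. Jonsson, Krokhin and Kuivinen showed that hard constraint languages
are hard to approximate even on satisfiable instances, and they asked for the
best possible ratio. We determine this ratio for every family of relations
that is closed under substituting polynomials of a finite algebra with a
Mal'cev operation. The optimal algorithm solves a linear system over the
largest abelian quotient of the algebra, and applies random homomorphisms to
its solutions. The matching \cc{NP}-hardness result uses no conjecture, and it
holds when each variable occurs a bounded number of times. We apply the
theorem to satisfiable systems of arbitrary equations over finite groups,
rings, quasigroups and all other finite Mal'cev algebras. The optimal ratio is
a computable constant. It equals 1 exactly for abelian algebras, and it is
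positive exactly for supernilpotent algebras. For the extraspecial group of odd
exponent $p$ and order $p^{e+1}$ it is $(1-p^{-e})/p$.
\end{abstract}

\section{Introduction}

Once an optimisation problem is known to have no polynomial-time approximation
scheme, the next task is to find the ratio at which approximation becomes
hard. For constraint satisfaction problems the answer can change completely
when the instance is promised to be satisfiable. Linear equations are the
standard example. A solvable system is handled by Gaussian elimination, while
on an almost solvable system it is \cc{NP}-hard to beat a random
assignment~\cite{Has01}. This paper is about the satisfiable case.

\begin{definition}[\prob{Max CSP}]
Let $\Delta$ be a finite set of relations on a finite set $A$. An instance of
\prob{Max CSP}$(\Delta)$ is a multiset of constraints, each of which applies a
relation from $\Delta$ to a tuple of variables. The \emph{value} of an
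assignment is the fraction of constraints that it satisfies. The problem has a
\emph{hard $(1,s)$-gap} if it is \cc{NP}-hard to distinguish satisfiable
instances from instances in which every assignment has value at most $s$.
\end{definition}

As in~\cite{JKK}, the suffix -$B$ means that hardness holds for some constant
bound on the number of occurrences of each variable.

Jonsson, Krokhin and Kuivinen~\cite{JKK} proved that the algebraic condition
for \cc{NP}-hardness of the decision problem gives \prob{Max CSP}$(\Delta)$-$B$
a hard $(1,s)$-gap for some $s<1$. By the dichotomy theorem of
Bulatov~\cite{Bul17} and Zhuk~\cite{Zhu20}, satisfiable instances of all other
languages can be solved exactly. The value of the constant was left open
in~\cite{JKK}. It was left open in particular for their application to
\prob{Eq}$_G$, the problem of satisfying arbitrary equations over a finite
group $G$, for which they obtained a gap of unspecified size whenever $G$ is
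non-abelian.

Below completeness 1 the constants are now understood. They are given by
Raghavendra's theorem~\cite{Rag08}, which assumes the Unique Games Conjecture,
and a proof of that conjecture has recently been announced~\cite{UG}. At
completeness 1 they are known only for particular families of predicates. Three
results are close to our subject. H\aa stad~\cite{Has13} showed that the optimal
ratio for satisfiable equations of degree $d\ge2$ over $\F_2$ is
$2^{1-d}-2^{1-2d}$. Bhangale and Khot~\cite{BK21} answered a question
from~\cite{EHR} by showing that it is $1/|[G,G]|$ for group equations in which
no variable is repeated. Bhangale and Zhang~\cite{BZ26} extended this to
constraints $xyz\in S$, under a condition on $S\subseteq G$. There is also a
general programme of Bhangale, Khot and Minzer~\cite{BKM}. For a class of
ternary predicates it provides an algorithm and a matching dictatorship test,
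but not \cc{NP}-hardness.

We study a class of problems that is defined by an algebraic closure property.
Let $\A$ be a finite algebra with universe $A$ and finitely many basic
operations. A \emph{polynomial} of $\A$ is a function built from variables,
constants and basic operations. We call $\A$ a \emph{Mal'cev algebra} if it has
a polynomial $m$ with
\[
m(x,y,y)=m(y,y,x)=x .
\]
Groups, rings, modules, Lie rings and quasigroups are Mal'cev algebras. In a
group one can take $m(x,y,z)=xy^{-1}z$.

\begin{definition}[Closed family]
A family $\Gamma$ of relations on $A$, not all empty, is \emph{closed over
$\A$} if, for every $k$-ary $R\in\Gamma$ and all $n$-ary polynomials
$f_1,\ldots,f_k$ of $\A$, it contains
$\{y\in A^n \mid (f_1(y),\ldots,f_k(y))\in R\}$.
\end{definition}

\noindent\textbf{Example:} The solution sets of all equations $f(x)=g(x)$
between polynomials of $\A$ form a closed family $\Gamma_\A$. The zero sets of
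all polynomials of degree at most $d$ over $\F_2$ form a family that is closed
over the group $\mathbb{Z}_2$. Any set of relations on $A$ generates a closed
family. The relations need not be preserved by any operation of $\A$.

\medskip
\noindent\textbf{Result A (The exact gap for closed families):} For every
family $\Gamma$ that is closed over a finite Mal'cev algebra there is a number
$\theta(\Gamma)$, given by the min-max formula~\eqref{eq:theta}, with the
following properties. For every finite $\Delta\subseteq\Gamma$, an assignment
of value at least $\theta(\Gamma)$ can be found in polynomial time on
satisfiable instances of \prob{Max CSP}$(\Delta)$. For every $s$ with
$\theta(\Gamma)<s<1$, some finite $\Delta\subseteq\Gamma$ gives
\prob{Max CSP}$(\Delta)$-$B$ a hard $(1,s)$-gap.

\medskip
The algorithms in~\cite{BK21,BZ26,Has13} derive linear equations from the
constraints and take a random solution. We start in the same way, but this
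algorithm is not optimal in general. It can be better to add up the images of
several solutions under different endomorphisms. Result~A shows that a finite
list of such roundings always suffices.

The hardness proof uses no Fourier analysis. If a correct proof satisfies an
equation $a=b$, then any argument $x$ of a constraint may be replaced by
$m(x,a,b)$. We make many such replacements at random. An assignment that
violates some of the equations then has all its arguments scrambled within the
classes of the congruence generated by the violations. Modulo that congruence
it satisfies the equations exactly. We can therefore impose exact algebraic
conditions on the assignment without spending any constraints on testing them.

Our second result concerns \prob{Eq}$_\A$, the problem of satisfying as many
equations as possible in a system of equations between polynomials of $\A$. The
polynomials may have any size, and may be given by circuits. Deciding
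solvability over a Mal'cev algebra is in \cc{P} if $\A$ is abelian and is
\cc{NP}-complete otherwise. This was proved for groups by Goldmann and
Russell~\cite{GR02} and in general by Larose and Z\'adori~\cite{LZ06}.

\medskip
\noindent\textbf{Result B (Approximability of satisfiable equations):} Let $\A$
be a finite Mal'cev algebra. The approximation threshold for satisfiable
instances of \prob{Eq}$_\A$ is the computable real number $\theta(\Gamma_\A)$.
Every smaller ratio is achieved in randomised polynomial time, and every larger
ratio is \cc{NP}-hard. The threshold is 1 if and only if $\A$ is abelian, and
it is positive if and only if $\A$ is supernilpotent.

\medskip
A finite group or associative ring is supernilpotent exactly when it is
nilpotent. Thus Result~B completes the study of satisfiable \prob{Eq}$_G$ begun
in~\cite{JKK}. The answer differs from the ratio $1/|[G,G]|$ of~\cite{BK21}. It
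is $0$ for $S_3$, and it is $(p^2-1)/p^3$ for the Heisenberg group of odd
order~$p^3$.

We do not settle the question of~\cite{JKK} for every individual finite
language. Closed families are infinite, and the language $\Delta$ in the
hardness part of Result~A depends on $s$.

The paper is organised as follows. Section~\ref{sec:prel} contains
preliminaries. Result~A is proved in Section~\ref{sec:A} and Result~B in
Section~\ref{sec:B}. Section~\ref{sec:concl} lists some open problems.

\section{Preliminaries}\label{sec:prel}

We write $[K]=\{1,\ldots,K\}$. Maps and operations act on tuples
coordinatewise. Distances between distributions are in total variation. For a
fixed finite abelian group $M$, a coset in $M^n$ is represented by one of its
elements and generators of its subgroup. Membership, intersections, sums,
projections, homomorphic images and uniform samples can then be computed in
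polynomial time.

\subsection{Label Cover}

A \prob{Label Cover} instance is a bipartite graph with sides $V$ and $U$,
together with a map $\pi_e:[K]\to[K']$ for each edge $e$. A labelling $\ell$
assigns elements of $[K]$ to $V$ and elements of $[K']$ to $U$. It satisfies
$e=(v,u)$ if $\pi_e(\ell(v))=\ell(u)$. We use Khot's smooth version of the
problem~\cite{Kho02}; see also~\cite[Appendix~A]{GRSW}.

\begin{theorem}\label{th:lc}
For every $\delta>0$ there are $K$ and $K'$ for which it is \cc{NP}-hard to
distinguish satisfiable \prob{Label Cover} instances from those in which no
labelling satisfies more than a $\delta$ fraction of the edges. This holds for
biregular graphs of constant degrees in which, for every $v\in V$ and all
distinct $p,p'\in[K]$, at most a $\delta$ fraction of the edges $e$ at $v$ have
$\pi_e(p)=\pi_e(p')$.
\end{theorem}

\subsection{Reduced Families}

A closed family is \emph{reduced} if, for all distinct $a,b\in A$, it has a
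unary relation that contains exactly one of $a$ and $b$. This notion plays the
role that cores play in~\cite{JKK}.

\begin{lemma}\label{lem:reduced}
If $\Gamma$ is closed over $\A$, then there are a quotient $\B$ of $\A$ and a
reduced family closed over $\B$ whose preimages are exactly the relations in
$\Gamma$.
\end{lemma}
\begin{proof}
Write $a\sim b$ if every unary relation in $\Gamma$ contains both or neither of
$a$ and $b$. Since $\Gamma$ is closed, unary polynomials preserve $\sim$, so it
is a congruence. Substituting constants for all but one argument of
$R\in\Gamma$ gives a unary relation in $\Gamma$. Hence membership in $R$ depends
only on the $\sim$-classes of the arguments. The images of the relations in
$\A/{\sim}$ form the required family.
\end{proof}

Corresponding instances over the two families have the same values. It is
therefore enough to prove Result~A for reduced families.

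\section{Result A: The Exact Gap for Closed Families}\label{sec:A}

The formal statement of Result~A is Theorem~\ref{th:A}. We collect the algebra
in Section~\ref{sec:alg}, define the threshold and give the algorithm in
Section~\ref{sec:round}, and prove hardness in Section~\ref{sec:hard}.

\subsection{Definitions and Results from Universal Algebra}\label{sec:alg}

From now on $\A$ is a finite Mal'cev algebra and $0$ is a fixed element of $A$.
We add all constants to the basic operations. This changes neither the
polynomials nor the congruences. Every homomorphism $\A^K\to\A/\alpha$ now
commutes with $m$ and maps $(a,\ldots,a)$ to the class $a/\alpha$. In
particular, it is surjective.

We write $\bot$ and $\top$ for the least and greatest congruence, and
$[\beta,\beta']$ for the commutator. An algebra is \emph{abelian} if
$[\top,\top]=\bot$, and \emph{nilpotent} if some iterated commutator
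$[\top,[\top,\ldots,[\top,\top]\ldots]]$ equals $\bot$.

\begin{theorem}[{\cite[Chapters 4, 5 and 7]{FM}}]\label{th:comm}
The following hold for Mal'cev algebras.
\begin{enumerate}
\item The commutator is symmetric, distributes over joins, and satisfies
$[\beta,\beta']\le\beta\wedge\beta'$.
\item A surjective homomorphism maps congruences to congruences, and it
preserves joins and commutators.
\item In an abelian algebra, $x+y=m(x,0,y)$ is an abelian group operation,
$m(x,y,z)=x-y+z$, and every polynomial is an additive map plus a constant.
\item In a nilpotent algebra, the maps $x\mapsto m(x,a,b)$ and
$x\mapsto m(a,b,x)$ are permutations for all $a$ and $b$.
\end{enumerate}
\end{theorem}

The map $x\mapsto m(x,a,b)$ sends the class of $a$ under any congruence into
the class of $b$. So in a finite nilpotent algebra all classes of a congruence
have the same size.

Put $\gamma=[\top,\top]$ and let $M$ be the abelian group of $\A/\gamma$. We
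write $\bar a$ for the image of $a$ in $M$. The quotient $\A/\alpha$ is abelian
exactly when $\alpha\ge\gamma$. In this case $\Hom(M,\A/\alpha)$ denotes the
group of additive maps, and $q_\alpha\in\Hom(M,\A/\alpha)$ is the quotient map.

An \emph{$n$-cube} is a map $c:\{0,1\}^n\to A$ of the form
$c(z)=f(a_1^{z_1},\ldots,a_n^{z_n})$, where $f$ is a polynomial and
$a_j^0,a_j^1$ are tuples of equal length for each $j$. The algebra is
\emph{supernilpotent} if there is an $n$ such that every $n$-cube $c$ satisfies
the following condition:
\begin{equation}\label{eq:tc}
\text{if } c(z,0)=c(z,1) \text{ for all } z\ne(1,\ldots,1),
\text{ then the same holds for } z=(1,\ldots,1).
\end{equation}
A polynomial $f$ is \emph{absorbing} at a tuple $o$ if $f(x)=f(o)$ whenever
$x_i=o_i$ for some $i$.

\begin{theorem}[\cite{AM10}]\label{th:super}
A supernilpotent Mal'cev algebra is nilpotent. A Mal'cev algebra that is not
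supernilpotent has non-constant absorbing polynomials of arbitrarily large
arity.
\end{theorem}

\subsection{Constraint Satisfaction and Rounding}\label{sec:round}

For a non-empty $S\subseteq A^k$, let $\hull(S)$ be the smallest coset in $M^k$
that contains $\bar s$ for every $s\in S$.

\begin{definition}[Rounding scheme]
A \emph{scheme} is a pair $\sigma=(\alpha,\Lambda)$, where $\alpha\ge\gamma$ is
a congruence and $\Lambda$ is a subgroup of $\Hom(M,\A/\alpha)$ that contains
$q_\alpha$. For a coset $H=h+H_0$ in $M^k$, put
\[
\sigma(H)=q_\alpha(h)+\sum_{\lambda\in\Lambda}\lambda(H_0)
\ \subseteq\ (A/\alpha)^k .
\]
A \emph{$\sigma$-sample} of $H$ is obtained by choosing $z\in\sigma(H)$
uniformly, and then choosing each $x_i$ independently and uniformly from the
class $z_i$.
\end{definition}

The coset $\sigma(H)$ does not depend on the choice of $h$, because
$q_\alpha\in\Lambda$. There are finitely many schemes. The scheme with
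$\alpha=\top$ gives a uniformly random tuple. The \emph{basic scheme} has
$\alpha=\gamma$ and $\Lambda$ generated by the identity, so that $\sigma(H)=H$.

A \emph{marked relation} is a pair $(R,S)$ with $R\in\Gamma$ and
$\emptyset\ne S\subseteq R$. Let $d_\sigma(R,S)$ be the probability that a
$\sigma$-sample of $\hull(S)$ lies in $R$. We define
\begin{equation}\label{eq:theta}
\theta(\Gamma)=\inf_{\PP}\ \max_\sigma\ \frac1{|\PP|}
\sum_{(R,S)\in\PP}d_\sigma(R,S),
\end{equation}
where $\PP$ ranges over the non-empty finite multisets of marked relations.

\begin{theorem}\label{th:A}
Let $\Gamma$ be a reduced family that is closed over a finite Mal'cev algebra
$\A$.
\begin{enumerate}
\item For every finite $\Delta\subseteq\Gamma$, a deterministic polynomial-time
algorithm finds an assignment of value at least $\theta(\Gamma)$ for every
satisfiable instance of \prob{Max CSP}$(\Delta)$.
\item For every $s$ with $\theta(\Gamma)<s<1$ there is a finite
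$\Delta\subseteq\Gamma$ such that \prob{Max CSP}$(\Delta)$-$B$ has a hard
$(1,s)$-gap.
\item If $\A$ is not supernilpotent, then $\theta(\Gamma)=0$.
\end{enumerate}
\end{theorem}

We prove the first part here. The elimination phase follows
H\aa stad~\cite{Has13}.

\medskip
\begin{proof}
Let the instance have $n$ variables. Since $\Gamma$ is closed, we may assume
that no variable is repeated within a constraint. We maintain a coset
$W\subseteq M^n$, which is initially $M^n$. For a constraint $C$ with relation
$R_C$, write $W|_C$ for the projection of $W$ onto its variables, and put
\[
S_C=\{r\in R_C \mid \bar r\in W|_C\}.
\]
Replace $W$ by $\{w\in W \mid w|_C\in\hull(S_C)\}$, and repeat until no
constraint changes $W$. The image of a satisfying assignment stays in $W$, so
every $S_C$ is non-empty. Each change at least halves $|W|$, so there are
$O(n)$ changes. At the end, $W|_C=\hull(S_C)$ for all $C$.

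Fix a scheme $\sigma$ and take a $\sigma$-sample of $W$ as the assignment. The
projection of $\sigma(W)$ onto the variables of $C$ is $\sigma(W|_C)$. Hence $C$
is satisfied with probability $d_\sigma(R_C,S_C)$. By~\eqref{eq:theta}, the
expected value is at least $\theta(\Gamma)$ for some $\sigma$.

We try all schemes and use the method of conditional expectations. After some
variables have been fixed, the tuple of $\alpha$-classes is uniform on a
computable coset, and the other variables are still independent and uniform
within their classes. The arities are bounded, so the conditional expectations
can be computed in polynomial time.
\end{proof}

\subsection{Proof of Result A}\label{sec:hard}

The hardness proof has two ingredients. Lemma~\ref{lem:scramble} describes the
effect of inserting equations into an argument, and Lemma~\ref{lem:hom}
describes the tables that satisfy those equations.

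Let $\kappa$ be the number of unary polynomials of $\A$, and put
$c_0=|A|^{-1}\kappa^{-|A|}$. A \emph{lifting} for a congruence $\alpha$ is a
choice of a distribution on each $\alpha$-class. It is \emph{admissible} if all
its probabilities are at least $c_0$ and, when $\A$ is nilpotent, all its
distributions are uniform.

\begin{lemma}\label{lem:scramble}
Let $\alpha$ be the congruence generated by a non-empty list of pairs
$(a_j,b_j)\in A^2$. Consider the Markov chain on $A$ with the step
\[
x\ \longmapsto\ m(x,g(a_j),g(b_j)),
\]
where the index $j$ and the unary polynomial $g$ are chosen uniformly. The chain
preserves every $\alpha$-class and is irreducible and aperiodic on it. The
stationary distributions on the classes form an admissible lifting.
\end{lemma}
\begin{proof}
The elements $g(a_j)$ and $g(b_j)$ are equal modulo $\alpha$, so the classes are
preserved. A constant $g$ fixes $x$, which gives aperiodicity.

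Let $Q$ be the transition matrix. Suppose that $(j,g)$ moves $x$ to $y$, and put
$g'(z)=m(x,g(z),g(b_j))$. Then $g'(a_j)=y$ and $g'(b_j)=x$, so $(j,g')$ moves
$y$ to $m(y,y,x)=x$. It follows that
\begin{equation}\label{eq:rev}
Q(x,y)\le\kappa\,Q(y,x)\qquad\text{for all } x,y .
\end{equation}
The step $(j,g)$ moves $g(a_j)$ to $g(b_j)$, and these pairs generate $\alpha$
as an equivalence relation. Together with~\eqref{eq:rev}, this proves
irreducibility.

Let $\nu$ be stationary on a class, and list its values as
$\nu_1\ge\nu_2\ge\cdots$. Let $X$ consist of the $i$ most likely elements and
$Y\ne\emptyset$ of the others. The flows between $X$ and $Y$ are equal, so
\[
\nu_i\sum_{x\in X,\,y\in Y}Q(x,y)
\ \le\ \nu_{i+1}\sum_{x\in X,\,y\in Y}Q(y,x)
\ \le\ \kappa\,\nu_{i+1}\sum_{x\in X,\,y\in Y}Q(x,y).
\]
The sum is positive, so $\nu_{i+1}\ge\nu_i/\kappa$. Since $\nu_1\ge1/|A|$, all
values are at least $c_0$. If $\A$ is nilpotent, then every step is a
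permutation by Theorem~\ref{th:comm}, and $\nu$ is uniform.
\end{proof}

Now let $F:\A^K\to\B=\A/\alpha$ be a homomorphism. For $p\in[K]$, let $\eta_p$
be the congruence of $\A^K$ that relates tuples agreeing outside coordinate $p$,
and put $\beta_p=F(\eta_p)$. The join of the $\eta_p$ is $\top$, and
$\eta_p\wedge\eta_{p'}=\bot$ for $p\ne p'$. Theorem~\ref{th:comm} gives
\begin{equation}\label{eq:beta}
\bigvee_p\beta_p=\top,\qquad [\beta_p,\beta_{p'}]=\bot\quad(p\ne p').
\end{equation}

\begin{lemma}\label{lem:affine}
If $\B$ is abelian, then there are unique $\varphi_p\in\Hom(M,\B)$ with
$F(f)=\sum_p\varphi_p(\overline{f(p)})$ for all $f\in A^K$. They satisfy
$\sum_p\varphi_p=q_\alpha$.
\end{lemma}
\begin{proof}
Let $\psi_p(a)$ be the value of $F$ on the tuple with $a$ in coordinate $p$ and
$0$ elsewhere. Since $F$ commutes with $m$ and $m(a,0,0)=m(0,0,a)=a$, we have
$F(f)=\sum_p\psi_p(f(p))$ and $\psi_p(m(a,0,b))=\psi_p(a)+\psi_p(b)$.

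The $p$th projection maps $\eta_p$ onto $\top$, so it maps $[\eta_p,\eta_p]$
onto $\gamma$. Thus, for $(a,b)\in\gamma$, there is a pair
$(f,f')\in[\eta_p,\eta_p]\le\eta_p$ with $f(p)=a$ and $f'(p)=b$. As $\B$ is
abelian, $F(f)=F(f')$, and so $\psi_p(a)=\psi_p(b)$. Hence $\psi_p$ induces an
additive map $\varphi_p$ on $M$. Uniqueness is clear, and the last claim follows
by evaluating $F$ on constant tuples.
\end{proof}

A \emph{type} is either a congruence $\alpha\not\ge\gamma$, or a pair
$(\alpha,\Lambda)$ with $\alpha\ge\gamma$ and $\Lambda$ any subgroup of
$\Hom(M,\A/\alpha)$. For a type $\tau$ with congruence $\alpha$, and a
homomorphism $F$ into $\A/\alpha$, the set of \emph{exceptional coordinates} is
\[
P_\tau(F)=
\begin{cases}
\{p \mid [\beta_p,\beta_p]\ne\bot\} & \text{if } \tau=\alpha,\\
\{p \mid \varphi_p\notin\Lambda\} & \text{if } \tau=(\alpha,\Lambda).
\end{cases}
\]
For $\pi:[K]\to[K']$, let $F^\pi$ be the homomorphism $f\mapsto F(f\circ\pi)$ on
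$\A^{K'}$. Let $J$ bound the number of congruences of $\A$, the number of types,
and the orders of the groups $\Hom(M,\A/\alpha)$.

The next lemma separates coordinates that are repeated many times from the
others. Similar arguments are used for promise equations by Larrauri and
\v{Z}ivn\'y~\cite{LaZ}; see~\cite{Jam26} for promise equations over Mal'cev
algebras.

\begin{lemma}\label{lem:hom}
For every $L\ge1$ and every homomorphism $F:\A^K\to\A/\alpha$, one of the
following holds.
\begin{enumerate}
\item[(a)] There is a type $\tau$ with congruence $\alpha$ such that
$P=P_\tau(F)$ satisfies $1\le|P|\le LJ$, and
$\emptyset\ne P_\tau(F^\pi)\subseteq\pi(P)$ for every $\pi$ that is injective
on~$P$.
\item[(b)] There is a scheme $(\alpha,\Lambda)$ such that every $\varphi_p$ lies
in $\Lambda$, and $\Lambda$ is generated by the maps that occur at least $L$
times among $\varphi_1,\ldots,\varphi_K$.
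\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that $\A/\alpha$ is not abelian, and take $\tau=\alpha$.
By~\eqref{eq:beta}, $\bot\ne[\top,\top]=\bigvee_p[\beta_p,\beta_p]$, so $P$ is
non-empty. The same argument applies to $F^\pi$. Also by~\eqref{eq:beta},
distinct exceptional coordinates have distinct congruences $\beta_p$, so
$|P|\le J$. The congruence attached to coordinate $j$ of $F^\pi$ lies below
$\bigvee_{\pi(p)=j}\beta_p$. Its commutator with itself therefore lies below
$\bigvee_{\pi(p)=j}[\beta_p,\beta_p]$, which is $\bot$ unless $j\in\pi(P)$. This
proves~(a).

Suppose now that $\A/\alpha$ is abelian. Let $\Lambda$ be generated by the maps
that occur at least $L$ times, and take $\tau=(\alpha,\Lambda)$. Then
$|P|\le LJ$. If $P$ is empty, then $q_\alpha=\sum_p\varphi_p\in\Lambda$, and (b)
holds. Otherwise, note that the $j$th component of $F^\pi$ is
$\sum_{\pi(p)=j}\varphi_p$. If $\pi$ is injective on $P$, this sum lies outside
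$\Lambda$ exactly when $j\in\pi(P)$. Hence (a) holds.
\end{proof}

For a scheme $\sigma=(\alpha,\Lambda)$ and a lifting $\nu$ for $\alpha$, define
$d_{\sigma,\nu}(R,S)$ in the same way as $d_\sigma(R,S)$, but with each $x_i$
drawn from its class according to $\nu$.

\begin{proposition}\label{prop:red}
Let $\PP$ be a non-empty finite multiset of marked relations. Suppose that the
average of $d_{\sigma,\nu}$ over $\PP$ is at most $s_0$ for every scheme
$\sigma$ and every admissible lifting $\nu$. Then, for every $s$ with
$s_0<s<1$, some finite $\Delta\subseteq\Gamma$ gives
\prob{Max CSP}$(\Delta)$-$B$ a hard $(1,s)$-gap.
\end{proposition}
\begin{proof}
Put $\eps=(s-s_0)/3$. For $(R,S)\in\PP$, fix $h\in S$ and write
$\hull(S)=\bar h+H_0$. For uniform $r\in S$, the support of $\bar r-\bar h$
contains $0$ and generates $H_0$. We can therefore choose $L$ so that, for all
members of $\PP$, a sum of $L$ or more independent copies is within $\eps/J$ of
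uniform on $H_0$. Choose $\delta>0$ with
\[
\delta(LJ)^2\le\tfrac12\qquad\text{and}\qquad\delta<\frac{\eps}{2LJ^2},
\]
and take an instance from Theorem~\ref{th:lc}.

\medskip\noindent\textbf{The construction.} We use long codes~\cite{BGS}. There
is a variable $X_v(f)$ for each $v\in V$ and $f\in A^K$, and a variable $X_u(f)$
for each $u\in U$ and $f\in A^{K'}$. The \emph{checks at $v$} are the following
pairs of polynomial expressions:
\begin{itemize}
\item $\bigl(o(X_v(f_1),\ldots,X_v(f_t)),\ X_v(o(f_1,\ldots,f_t))\bigr)$, for
every basic operation $o$ of arity $t\ge0$ and all $f_1,\ldots,f_t\in A^K$;
\item $\bigl(X_u(f),\ X_v(f\circ\pi_e)\bigr)$, for every edge $e=(v,u)$ and all
$f\in A^{K'}$.
\end{itemize}
The number of checks is a constant. So only finitely many chains can arise in
Lemma~\ref{lem:scramble} from the values of the checks. Let $k_{\max}$ be the
largest arity in $\PP$. Choose $T$ so that each of these chains, from any
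starting point, is within $\eps/k_{\max}$ of its stationary distribution after
$T$ steps.

To \emph{scramble} an expression $x$ at $v$, repeat the following $T$ times.
Choose a check $(a,b)$ at $v$ and a unary polynomial $g$ uniformly, and replace
$x$ by $m(x,g(a),g(b))$.

A random constraint is generated as follows.
\begin{enumerate}
\item Choose $v\in V$ and $(R,S)\in\PP$ uniformly. Let $k$ be the arity of $R$.
\item Choose $r^1,\ldots,r^K\in S$ independently and uniformly. For $i\in[k]$,
define $f_i\in A^K$ by $f_i(p)=r^p_i$.
\item Scramble $X_v(f_1),\ldots,X_v(f_k)$ independently at $v$, and require the
resulting tuple to lie in $R$.
\end{enumerate}
The instance lists all outcomes, with multiplicities proportional to their
probabilities. Each constraint uses a relation in $\Gamma$, because $\Gamma$ is
closed. This relation is determined by the projections at $v$ and a bounded
number of choices, so it belongs to a finite set $\Delta$ that does not depend
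on the input. Every $v$ contributes a constant number of constraints. They
involve only the tables of $v$ and its neighbours, so the number of occurrences
of each variable is bounded.

\medskip\noindent\textbf{Completeness.} Let $\ell$ satisfy all edges, and set
$X_w(f)=f(\ell(w))$ for all $w\in V\cup U$. The two sides of every check are
then equal, so scrambling changes no value. The tuple in step~3 equals
$r^{\ell(v)}$, which lies in $R$.

\medskip\noindent\textbf{Soundness.} Suppose that no labelling satisfies more
than a $\delta$ fraction of the edges, and fix any assignment. For $v\in V$, let
$\alpha_v$ be the congruence generated by the values of the checks at $v$. Then
$F_v(f)=X_v(f)/\alpha_v$ is a homomorphism $\A^K\to\A/\alpha_v$, and
\begin{equation}\label{eq:minor}
X_u(f)/\alpha_v=F_v^{\pi_e}(f)\qquad\text{for every edge } e=(v,u)
\text{ and all } f\in A^{K'} .
\end{equation}

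We first show that at most an $\eps$ fraction of the $F_v$ satisfy
Lemma~\ref{lem:hom}(a). Otherwise a single type $\tau$, with congruence
$\alpha$, witnesses (a) for a set $V'$ of at least $(\eps/J)|V|$ vertices. Give
each $v\in V'$ a uniformly random label from $P_\tau(F_v)$. For $u\in U$, if
$X_u$ modulo $\alpha$ is a homomorphism with a non-empty set $P_\tau$, give $u$
a fixed label from that set. Label all other vertices arbitrarily.

Let $v\in V'$. By smoothness, $\pi_e$ is injective on $P_\tau(F_v)$ for at least
half of the edges $e=(v,u)$ at $v$. For such an edge, (a) and~\eqref{eq:minor}
show that the label of $u$ lies in $\pi_e(P_\tau(F_v))$. The edge is thus
satisfied with probability at least $1/(LJ)$. The expected fraction of satisfied
edges is at least $\eps/(2LJ^2)>\delta$, which is a contradiction.

Now let $F_v$ satisfy (b) with the scheme $\sigma=(\alpha_v,\Lambda)$, and fix
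$(R,S)$. By Lemma~\ref{lem:affine},
\[
\bigl(F_v(f_1),\ldots,F_v(f_k)\bigr)
=q_{\alpha_v}(\bar h)+\sum_{p=1}^K\varphi_p\bigl(\overline{r^p}-\bar h\bigr).
\]
Group the terms according to the map $\varphi_p$. If $\lambda$ occurs at least
$L$ times, then its terms have a sum within $\eps/J$ of uniform on
$\lambda(H_0)$. There are at most $J$ such maps and they generate $\Lambda$. So
their total contribution is within $\eps$ of uniform on
$\sum_{\lambda\in\Lambda}\lambda(H_0)$. The other terms are independent of these
and lie in the same subgroup. Hence the displayed tuple is within $\eps$ of
uniform on $\sigma(\hull(S))$.

Lemma~\ref{lem:scramble} gives an admissible lifting $\nu$ that depends only on
the values of the checks at $v$. Up to a total error of $\eps$, scrambling
replaces the $k$ arguments by independent $\nu$-samples from their classes.
Neither $\sigma$ nor $\nu$ depends on $(R,S)$. A random constraint at $v$ is
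therefore satisfied with probability at most $s_0+2\eps$. The assignment has
value at most $s_0+3\eps=s$.
\end{proof}

We can now prove the last two parts of Theorem~\ref{th:A}.

\medskip
\begin{proof}
\textbf{Case 1: $\A$ is supernilpotent.} Then $\A$ is nilpotent, so admissible
liftings are uniform and $d_{\sigma,\nu}=d_\sigma$. Choose $\PP$ for which the
maximum in~\eqref{eq:theta} is less than $s$, and apply
Proposition~\ref{prop:red}.

\medskip\noindent\textbf{Case 2: $\A$ is not supernilpotent.} By
Theorem~\ref{th:super} there is, for arbitrarily large $n\ge2$, an $n$-ary
polynomial $f$ that is absorbing at some $o$ and has $f(w)\ne f(o)$ for some
$w$. Put $a=f(o)$ and $b=f(w)$. Since $\Gamma$ is reduced, some unary
$Z\in\Gamma$ contains exactly one of $a$ and $b$. The polynomial
$z\mapsto m(a,z,b)$ exchanges $a$ and $b$, so we may assume that $b\in Z$ and
$a\notin Z$. Define
\[
R=\{(x,y)\in A^n\times A^n \mid m(f(x),a,f(y))\in Z\}\ \in\ \Gamma .
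\]
This relation contains $(w,y)$ and $(y,w)$ whenever $y_i=o_i$ for some $i$.
Within these tuples any single coordinate can be varied freely, so
$\hull(R)=M^{2n}$. For every scheme, $\sigma(\hull(R))$ is then all of
$(A/\alpha)^{2n}$. Under any admissible lifting, the $2n$ coordinates of the
sample are independent and take each value with probability at least $c_0/|A|$.
If both $x$ and $y$ agree with $o$ somewhere, then $(x,y)\notin R$. Thus
\[
d_{\sigma,\nu}(R,R)\le2\,(1-c_0/|A|)^n ,
\]
and this tends to $0$ as $n$ grows. The uniform lifting is admissible, so
$\theta(\Gamma)=0$. Proposition~\ref{prop:red} gives the hard gap for every
$s>0$.
\end{proof}

\section{Result B: Approximability of Satisfiable Equations}\label{sec:B}

The family $\Gamma_\A$ contains all singletons, so it is reduced. We write
$\theta(\A)$ for $\theta(\Gamma_\A)$.

\begin{theorem}\label{th:B}
Let $\A$ be a finite Mal'cev algebra.
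\begin{enumerate}
\item For every $\eps>0$, a randomised polynomial-time algorithm finds, with
high probability, an assignment of value at least $\theta(\A)-\eps$ for every
satisfiable instance of \prob{Eq}$_\A$.
\item For every $s$ with $\theta(\A)<s<1$, \prob{Eq}$_\A$ has a hard
$(1,s)$-gap, even for equations of bounded size and with bounded occurrences.
\item We have $\theta(\A)=1$ if and only if $\A$ is abelian, and
$\theta(\A)>0$ if and only if $\A$ is supernilpotent.
\item The real number $\theta(\A)$ is computable.
\end{enumerate}
\end{theorem}

Theorem~\ref{th:A} supplies the hardness. The rest of the proof has the
following steps:
\begin{enumerate}
\item Lemma~\ref{lem:density} shows that, over a supernilpotent algebra, an
equation with one solution above a coset has many solutions there.
\item Lemma~\ref{lem:hull} uses this to compute hulls for equations with any
number of variables.
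\item Lemma~\ref{lem:arity} bounds the number of variables needed to
approximate $\theta(\A)$.
\end{enumerate}

\subsection{Equations over Supernilpotent Algebras}

In this subsection $\A$ is supernilpotent, and $n$ is as in~\eqref{eq:tc}. For a
coset $H\subseteq M^k$, let $\widetilde H$ be its preimage in $A^k$. This set is
closed under $m$.

Ramsey arguments like the next one were used to solve single equations
in~\cite{GR02,IK22,Kom18}, and the density of solutions in the whole space is
studied in~\cite{KK20}. We need a bound above every coset.

\begin{lemma}\label{lem:density}
There is a $\delta_0>0$ such that, for every $k$-ary $R\in\Gamma_\A$ and every
coset $H\subseteq M^k$, the set $R\cap\widetilde H$ is either empty or of size
at least $\delta_0|\widetilde H|$.
\end{lemma}
\begin{proof}
We first show that two $n$-cubes $c,c'$ that agree outside a vertex $w$ also
agree at $w$. By symmetry, let $w=(1,\ldots,1)$. The cube
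$z\mapsto m(c(z),c'(z),c'(w))$ equals $c'(w)$ outside $w$, and it equals $c(w)$
at $w$. Condition~\eqref{eq:tc} gives $c(w)=c'(w)$.

Let $R$ be defined by $f=g$, and let $h\in R\cap\widetilde H$. For a constant
$D$ to be fixed, choose $y^1,\ldots,y^D\in\widetilde H$ independently and
uniformly. For $z\subseteq[D]$ put $x^0=h$ and
\[
x^j=\begin{cases} m(x^{j-1},h,y^j)&\text{if } j\in z,\\
m(x^{j-1},h,h)=x^{j-1}&\text{if } j\notin z,\end{cases}
\]
and let $x(z)=x^D$. If $z\ne\emptyset$, then $x(z)$ is uniform on
$\widetilde H$. Indeed, by Theorem~\ref{th:comm} it is a bijective function of
$y^{\max z}$ once the other tuples are fixed.

Fix the tuples $y^j$ and put $c(z)=(f(x(z)),g(x(z)))$. Both components are
$D$-cubes, and their $n$-dimensional faces are $n$-cubes. By Ramsey's theorem we
can choose $D$, depending only on $\A$, so that there is always an
$I\subseteq[D]$ of size $|A|^{2n}+n$ on whose subsets of size less than $n$ the
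value $c(z)$ depends only on $|z|$. By induction and the first paragraph, the
same is true for all $z\subseteq I$. Write $c_j$ for the value on sets of
size~$j$.

Two of the windows $(c_j,\ldots,c_{j+n-1})$ with $0\le j\le|A|^{2n}$ are equal,
say those at $j<j'$. If $j>0$, the first paragraph, applied to the bottom
vertex, shows that the windows at $j-1$ and $j'-1$ are equal too. Hence
$c_0=c_{j'-j}$. Since $x(\emptyset)=h$ is a solution, so is $x(z)$ for some
$z\ne\emptyset$. This holds for every choice of the $y^j$, and the union bound
proves the lemma with $\delta_0=2^{-D}$.
\end{proof}

\begin{lemma}\label{lem:hull}
Given an equation with solution set $R$ and a coset $H$ with
$S=R\cap\widetilde H\ne\emptyset$, one can compute $\hull(S)$ in randomised
polynomial time, with exponentially small probability of error.
\end{lemma}
\begin{proof}
Sample uniformly from $\widetilde H$, and maintain the hull $H'$ of the
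solutions found so far. A sample is a solution with probability at least
$\delta_0$. In particular, $|\hull(S)|\ge\delta_0|H|$.

Suppose that a solution has been found and $H'\ne\hull(S)$. Then $H'$ lies in a
subcoset of $\hull(S)$ of prime index, and this index is at most $|A|$. Some
other coset of the same subgroup has a solution above it. By
Lemma~\ref{lem:density}, the next sample enlarges $H'$ with probability at least
$\delta_0^2/|A|$. Each enlargement at least doubles $|H'|$, so polynomially many
samples suffice.
\end{proof}

\begin{lemma}\label{lem:arity}
From $\eps>0$ one can compute a number $k_0$ with the following property. For
every marked relation $(R,S)$ of $\Gamma_\A$ there is a marked relation
$(R',S')$ of arity at most $k_0$ with
$|d_\sigma(R',S')-d_\sigma(R,S)|\le\eps$ for all schemes $\sigma$.
\end{lemma}
\begin{proof}
Let $R$ have arity $k$, fix $h\in S$, and write $H=\hull(S)=\bar h+H_0$. We may
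assume that $S=R\cap\widetilde H$, as this does not change the hull.

Let $\mu$ be the distribution of $\bar y-\bar h$ for uniform $y\in S$. Its
density on $H_0$ is at most $1/\delta_0$, so
$\sum_\chi|\hat\mu(\chi)|^2\le1/\delta_0$, where $\chi$ ranges over the
characters of $H_0$. A non-trivial character takes at least two values on the
support of $\mu$. Its level sets are cosets of index at most $|A|$, so by
Lemma~\ref{lem:density} each of these values has probability at least
$\delta_0/|A|$. Hence $|\hat\mu(\chi)|\le1-c$ for some $c>0$ that depends only
on $\A$. It follows that a sum of $L$ independent $\mu$-samples is within
\begin{equation}\label{eq:mix}
(1-c)^{L-1}\delta_0^{-1/2}
\end{equation}
of uniform on $H_0$. This bound does not depend on $k$.

Choose independently $y^1,\ldots,y^t$ uniformly from $S$, and
$y^{t+1},\ldots,y^{2t}$ uniformly from $A^k$. Introduce $2t$ blocks of variables
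$Y^j=(Y^j_{a,b})_{a,b\in A}$. Define a polynomial map $x(Y)=x^{2t}$ by $x^0=h$
and
\[
x^j_i=m\bigl(x^{j-1}_i,\ h_i,\ Y^j_{h_i,\,y^j_i}\bigr).
\]
Let $R'=\{Y\mid x(Y)\in R\}$. Call a block \emph{off} if $Y^j_{a,b}=a$ for all
$a,b$, and \emph{on} if $Y^j_{a,b}=b$ for all $a,b$. Let $S'$ consist of the
assignments in which at most one of the first $t$ blocks is on and all other
blocks are off. These are mapped to $h,y^1,\ldots,y^t$, so $S'\subseteq R'$.

Fix $\sigma=(\alpha,\Lambda)$. A $\sigma$-sample $Y$ of $\hull(S')$ is obtained
by choosing $\lambda_1,\ldots,\lambda_t\in\Lambda$ independently and uniformly,
putting $\lambda_j=0$ for $j>t$, and choosing each $Y^j_{a,b}$ uniformly in the
class $q_\alpha(\bar a)+\lambda_j(\bar b-\bar a)$. Thus
\begin{equation}\label{eq:xY}
x(Y)/\alpha=q_\alpha(\bar h)+\sum_{j\le t}\lambda_j\bigl(\overline{y^j}-\bar h\bigr).
\end{equation}

Take two independent samples $Y$ and $Y'$. Call a block $Y^j$ with $j>t$
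\emph{balanced} if, for every $a$, the map $b\mapsto Y^j_{a,b}$ takes all values
in $a/\alpha$ equally often. Such blocks exist because the class size divides
$|A|$. Call the pair $(Y,Y')$ \emph{typical} if the following hold:
\begin{itemize}
\item for each $\lambda\in\Lambda$, both $(\lambda,0)$ and $(0,\lambda)$ occur
at least $L$ times among the pairs $(\lambda_j,\lambda'_j)$ with $j\le t$;
\item for some $j>t$ the block $Y^j$ is balanced and $Y'^j$ is off, and for some
other $j>t$ the roles are reversed.
\end{itemize}
Given $\xi>0$, choose $L$ so that~\eqref{eq:mix} is at most $\xi/(2J)$. Then
choose $t$ so that, for every scheme, the pair is typical with probability at
least $1-\xi$.

Fix a typical pair and let the $y^j$ be random. By~\eqref{eq:xY}, the pair
$(x(Y),x(Y'))$ modulo $\alpha$ is within $\xi$ of uniform on $\sigma(H)^2$. Each
step $j>t$ applies class-preserving permutations to the two tuples, and these
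permutations are independent of the earlier steps. If one block is balanced and
the other is off, the step makes one tuple uniform in its class and leaves the
other unchanged, by Theorem~\ref{th:comm}. This happens to each of the two
tuples. Hence $(x(Y),x(Y'))$ is within $\xi$ of two independent $\sigma$-samples
of $H$.

Write $d=d_\sigma(R,S)$ and $d'=d_\sigma(R',S')$. We have shown that, over the
choice of the $y^j$, $|\mathbb{E}\,d'-d|\le2\xi$ and
$|\mathbb{E}\,d'^2-d^2|\le2\xi$. So $\mathbb{E}(d'-d)^2\le6\xi$. There are at
most $J$ schemes. With $\xi=\eps^2/(6J)$, some choice of the $y^j$ works for all
of them, and we take $k_0=2t|A|^2$.
\end{proof}

\subsection{Main Result}

We now assemble the proof of Theorem~\ref{th:B}.

\medskip
\begin{proof}
Part~2 follows from Theorem~\ref{th:A}, since each of the finitely many
relations used there is defined by a fixed equation. If $\A$ is not
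supernilpotent, then $\theta(\A)=0$ and parts~1 and~4 are trivial. Abelian
algebras are supernilpotent, so for the remaining claims we may assume that $\A$
is supernilpotent.

For part~1, run the algorithm of Section~\ref{sec:round}, and compute the hulls
by Lemma~\ref{lem:hull}. For some scheme, a sample has expected value at least
$\theta(\A)$, and so it has value at least $\theta(\A)-\eps$ with probability at
least $\eps$. Take many samples for each scheme and return the best one.

For part~3, the basic scheme samples uniformly above $\hull(S)$, so
Lemma~\ref{lem:density} gives $\theta(\A)\ge\delta_0$. If $\A$ is abelian, then
every non-empty $R\in\Gamma_\A$ is a coset. Hence $\hull(S)\subseteq R$ and
$\theta(\A)=1$. If $\A$ is not abelian, then every class of every
$\alpha\ge\gamma$ has at least two elements. The equation $x=0$ then shows that
$\theta(\A)\le1/2$.

For part~4, Lemma~\ref{lem:arity} shows that restricting~\eqref{eq:theta} to
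arity at most $k_0$ changes its value by at most $\eps$. The marked relations of
these arities can be listed, and the restricted infimum is the value of a finite
linear program.
\end{proof}

\subsection{Extraspecial Groups}

We finish by evaluating the threshold for an infinite family of groups. Let $p$
be an odd prime, let $e\ge2$ be even, and let $\omega$ be a non-degenerate
alternating form on $E=\F_p^e$. The extraspecial group of exponent $p$ and order
$p^{e+1}$ is $G=E\times\F_p$ with the product
\[
(a,s)(b,t)=\bigl(a+b,\ s+t+\tfrac12\omega(a,b)\bigr).
\]
Here $M=E$, and the commutator of $(a,s)$ and $(b,t)$ is $(0,\omega(a,b))$.

\begin{proposition}\label{prop:heis}
$\theta(G)=(1-p^{-e})/p$.
\end{proposition}
\begin{proof}
Let $R$ be defined by $[x,y]=(0,1)$. For fixed $a\ne0$, the differences between
solutions $b$ of $\omega(a,b)=1$ form the hyperplane $a^\perp$. These
hyperplanes span $E$. By symmetry in the two arguments, $\hull(R)=E^2$. Every
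scheme thus samples uniformly from $G^2$, and $d_\sigma(R,R)=(1-p^{-e})/p$. This
is the upper bound.

For the lower bound we use $\sigma=(\gamma,\End E)$. In the variables
$(a_i,s_i)$, any equation is equivalent to a pair of conditions
\[
\sum_i n_ia_i=a_0,\qquad \sum_i n_is_i+Q(a_1,\ldots,a_k)=0 ,
\]
where $n_i\in\F_p$ and $Q$ is an affine function plus a linear combination of
the forms $\omega(a_i,a_j)$. Let $S$ be a non-empty set of solutions, with
$\hull(S)=h+H_0$. The sum $\sum_in_ia_i$ vanishes on $H_0$, and hence on every
$\lambda(H_0)$. So the first condition holds on all of $\sigma(\hull(S))$. If
some $n_i$ is non-zero, then the second condition holds with probability $1/p$.
Assume from now on that all $n_i$ are zero.

The subspace $\sum_\lambda\lambda(H_0)$ of $\F_p^k\otimes E$ is invariant under
$\End E$. It therefore equals $N\otimes E$ for a subspace $N\le\F_p^k$. A basis
of $N$ parametrises the sample by independent uniform vectors
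$b_1,\ldots,b_r\in E$. The quadratic part of $Q$ is given by an alternating form
on $N$, so for a suitable basis
\[
Q=\sum_{j=1}^t\omega(b_{2j-1},b_{2j})+(\text{an affine function of } b).
\]
If the affine part involves some $b_j$ with $j>2t$, then $Q$ is uniform on
$\F_p$. Otherwise, since $\omega$ is non-degenerate, translating the $b_j$ makes
the affine part constant. If $t=0$, this constant is zero because $Q(h)=0$. If
$t\ge1$, then $Q$ is uniform conditionally on $b_1\ne0$. In all cases $Q$
vanishes with probability at least $(1-p^{-e})/p$.
\end{proof}

\noindent\textbf{Example:} The endomorphisms are needed here. Let $p\ge5$ and
$\omega(a,b)=1$. Take many copies of $[x,y]=(0,1)$. Add one copy of
$[x,(c,0)]=1$ for each $c\in a^\perp$, and one copy of $[y,(c,0)]=1$ for each
$c\in b^\perp$. The system is satisfiable. Its solutions project to the
hyperbola $\{(ta,t^{-1}b)\mid t\in\F_p^*\}$, whose hull is the plane
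$\F_pa\times\F_pb$. A random solution of the derived linear system therefore
satisfies the repeated equation with probability $(p-1)/p^2$. This is less than
$\theta(G)$.

\section{Conclusions and Future Work}\label{sec:concl}

We have found the exact gap at location 1 for every family of relations that is
closed over a finite Mal'cev algebra, and one algorithm attains it in all cases.
For systems of equations, the threshold is computable, and it is positive
precisely for supernilpotent algebras.

The main open problem is still the one from~\cite{JKK}, namely to find the
optimal ratio for an arbitrary finite language. Our reduction enforces
consistency inside the arguments of each constraint, and this requires
substitutions whose length grows as the soundness approaches $\theta$. It says
nothing about the exact ratio of a language that admits no such substitutions.

Two further questions are closer to our methods. The first is whether Result~A
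extends to all Taylor algebras. The two-element lattice shows that a new idea is
needed, since a monotone function with $f(x,y,y)=x$ does not depend on its last
two arguments. The second is to describe $\theta(G)$ for all finite nilpotent
groups in terms of familiar invariants, as Proposition~\ref{prop:heis} does for
extraspecial groups of odd prime exponent.

\end{document}
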